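\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Om}{\mathcal O}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bX}{\mathbf X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}

\title{Expanding global solutions of the water wave equations\\ with a moving shoreline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Had\v zi\'c and Jang proved that expansion can keep a gas surrounded by a physical vacuum smooth for all time. We show that the same mechanism operates in the three-dimensional incompressible Euler equations with gravity, a free surface and a moving contact line. For an open set of irrotational data, a shallow mound of water released on a flat floor spreads forever without breaking. Its base grows linearly and its depth decays like $t^{-2}$. We also prove that every smooth irrotational solution of the flat-bottom shallow water equations with a nondegenerate shoreline is approximated by water waves, to second order in the shallowness parameter and up to the shoreline. For the expanding solutions the approximation is uniform in time. No symmetry or analyticity is assumed.
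\end{abstract}

\section{Introduction}

We study a finite volume of ideal incompressible fluid that lies on a horizontal floor and spreads under its own weight. The flow is irrotational and there is no surface tension. We choose units in which the horizontal extent and the speed of long waves are of order one, and we write the height above the floor as $\eps z$. The fluid occupies
\[
\Omega(t)=\{(x,z):x\in\omega(t),\ 0<z<h(t,x)\},
\]
where the wet region $\omega(t)\subset\mathbb R^2$ is bounded and $h=0$ on the shoreline $\pa\omega(t)$. The unknowns are $\omega$, $h$ and the velocity potential $\phi$. They satisfy
\begin{subequations}\label{WW}
\begin{alignat}{2}
\Delta_x\phi+\eps^{-2}\phi_{zz}&=0&&\quad\text{in }\Omega(t),\\
\phi_z&=0&&\quad\text{on }z=0,\\
\phi_t+\tfrac12|\nabla_x\phi|^2+\tfrac12\eps^{-2}\phi_z^2+z&=0&&\quad\text{on }z=h,\\
h_t+\nabla_x\phi\cdot\nabla h&=\eps^{-2}\phi_z&&\quad\text{on }z=h,
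\end{alignat}
\end{subequations}
and the shoreline moves with the fluid. We require a nonzero contact angle:
\begin{equation}\label{PV}
\nabla h\neq0\quad\text{on }\pa\omega(t).
\end{equation}
We call this problem W$_\eps$. Its formal limit as $\eps\to0$, with $\psi=\phi|_{z=h}$, is the shallow water system
\begin{equation}\label{SW}
h_t+\dv(h\nabla\psi)=0,\qquad \psi_t+\tfrac12|\nabla\psi|^2+h=0 .
\end{equation}
This is the planar isentropic Euler system with density $h$ and adiabatic exponent $\gamma=2$. In that language \eqref{PV} is the physical vacuum condition.

System \eqref{SW} has global affine solutions \cite{Thacker,Sideris}. With $B_1$ the unit disk, they are
\begin{equation}\label{affine}
\omega=A(t)B_1,\qquad h=\frac{c\,(1-|A^{-1}x|^2)}{2\det A},\qquad\nabla\psi=\dot AA^{-1}x,\qquad \ddot A=\frac{c\,A^{-\top}}{\det A},
\end{equation}
where $c>0$, $\det A>0$ and $A^\top\dot A$ is symmetric. Had\v zi\'c and Jang \cite{HJ} proved that the three-dimensional affine motions of a gas are nonlinearly stable for $1<\gamma\le\frac53$. Shkoller and Sideris \cite{SS} removed the upper bound on $\gamma$ and pointed out the application to shallow water.

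The motions \eqref{affine} do not solve W$_\eps$. It is therefore natural to ask whether the physical vacuum solutions of \eqref{SW} describe an actual liquid up to its shoreline, and whether expansion prevents singularities in the full equations. We answer both questions affirmatively.

\begin{theorem}[Global existence and the shallow water limit]\label{T1}
Let $(h,\psi)$ be a smooth solution of \eqref{PV}--\eqref{SW} on a time interval $[0,T]$ or $[0,\infty)$. In the second case assume that it is regular at infinity, as every solution \eqref{affine} is. Then, for all small $\eps$ and all initial data close to those of $(h,\psi)$, the problem {\em W}$_\eps$ has a unique solution on the same interval. If the data coincide, the two solutions differ by $O(\eps^2)$ up to the shoreline.

On $[0,\infty)$ this error bound holds uniformly in time after rescaling by the size of the mound. The diameter, the maximal depth and the contact angle are comparable to $1+t$, $\eps(1+t)^{-2}$ and $\eps(1+t)^{-3}$.
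\end{theorem}

\begin{remark}
The precise statement is Theorem~\ref{T2}, and regularity at infinity is defined in Definition~\ref{D:reg}. The global result covers small perturbations of a paraboloidal mound released from rest. It also covers mounds of arbitrary shape that are thrown outward fast enough. See Appendix~\ref{A:reg}.
\end{remark}

\begin{remark}
For each $k$, the free surface is $C^k$ up to the shoreline once $\eps$ is small in terms of $k$. Some restriction of this kind is expected, because harmonic functions in a wedge of angle $\eps$ have singular terms of order comparable to $1/\eps$. We do not treat vorticity, uneven floors or large contact angles.
\end{remark}

To our knowledge, Theorem~\ref{T1} is the first global existence theorem for an open set of water waves with a moving shoreline, and the first derivation of \eqref{SW} from the Euler equations in the presence of one. For the three-dimensional problem without surface tension we do not know of an earlier existence theorem even for short times.

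\subsection{Existence theories for water waves and vacuum boundaries}

When the free surface does not touch the bottom, local well-posedness is well understood \cite{Wu99,Lannes,IPTT}. Global solutions in three dimensions were constructed in \cite{Wu11,GMS} for small perturbations of an infinite ocean at rest, where waves decay by dispersion. The shallow water limit was justified for analytic data in \cite{Ov,KN} and for Sobolev data in \cite{AL,Ig}. These justifications require the depth to be bounded below.

The closest earlier work on W$_\eps$ is that of de Poyferr\'e \cite{dP}, who proved local a priori estimates for gravity waves with an emerging bottom and a small contact angle. In two dimensions, Kinsey and Wu \cite{KW} obtained estimates for waves meeting a wall at an angle, and Ming and Wang \cite{MW} proved local well-posedness in a corner with surface tension. Lannes and M\'etivier \cite{LM} solved the one-dimensional shoreline problem for the shallow water and Green--Naghdi models.

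For gases, the local theory of the physical vacuum is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}, with an Eulerian treatment by Ifrim and Tataru \cite{IT}. The global theory of \cite{HJ,SS} has recently been extended to a class of relativistic flows \cite{DHL}.

\subsection{Methodology and plan of the paper}

As in \cite{HJ}, we first factor out the expansion. System \eqref{SW} is invariant under a projective change of variables used by Serre \cite{Serre}. It maps $t\in[0,\infty)$ to $s=(1+t)^{-1}\in(0,1]$. Problem W$_\eps$ is not invariant. It becomes a water wave problem whose shallowness parameter is $\eps s^3$, so the global problem is a singular limit that takes place during the evolution. Three difficulties arise.

\begin{enumerate}
\item[(i)] The domain has an edge, and its thickness tends to zero. We split a harmonic function into its vertical mean and a remainder. The mean solves a degenerate elliptic equation of physical vacuum type, and the coupling to the remainder is small. This gives a gain of one derivative, uniformly in the thickness.

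\item[(ii)] We differentiate the equations in time and recover spatial derivatives by elliptic estimates, as in \cite{CS,dP}. However, the frequency of short waves grows as $s\to0$. The crude bound for this growth is $s^{-3}$, which is too fast for our argument. We prove that the vertical kinetic energy of a wave does not exceed its horizontal kinetic energy, up to a small error (Lemma~\ref{L:equi}). This improves the rate to $s^{-3/2}$. At that rate each wave eventually becomes long compared with the depth, and we can continue it by a shallow water parametrix.

\item[(iii)] The linear estimates lose derivatives. We use a Nash--Moser iteration \cite{Nash} with an approximate inverse \cite{Zehnder,Hamilton} and the good unknowns of \cite{Alinhac,Lannes}. The smoothing scale depends on time and follows the rate found in (ii).
\end{enumerate}

Section~\ref{S:form} contains the formulation and the precise theorem. Section~\ref{S:ell} gives the elliptic estimates and Section~\ref{S:en} the linear energy estimates. The theorem is proved in Section~\ref{S:it}. The appendices provide examples and the smoothing operators.

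\section{Formulation and main result}\label{S:form}

\subsection{A projective rescaling}

Put $s=(1+t)^{-1}$, $\tau=1-s$ and
\begin{equation}\label{resc}
\tilde x=sx,\qquad\tilde z=s^{-2}z,\qquad\phi=s\big(\tfrac12|x|^2-\eps^2z^2\big)+\tilde\phi(\tau,\tilde x,\tilde z).
\end{equation}
The explicit quadratic term satisfies the Laplace equation in \eqref{WW}, and its flow leaves $(\tilde x,\tilde z)$ fixed. It contributes $3\eps^2s^2z^2$ to the Bernoulli equation. We drop the tildes and set
\[
\mu=\eps^2s^6,\qquad\Pi(z)=z+3\eps^2s^4z^2 .
\]
Then W$_\eps$ becomes the following problem. The surface moves with the velocity $(\nabla_x\phi,\mu^{-1}\phi_z)$, and
\begin{equation}\label{WWr}
\Delta_x\phi+\mu^{-1}\phi_{zz}=0,\qquad\phi_z|_{z=0}=0,\qquad
\Big(\phi_\tau+\tfrac12|\nabla_x\phi|^2+\tfrac1{2\mu}\phi_z^2+\Pi\Big)\Big|_{z=h}=0 .
\end{equation}
For $\eps=0$ the same substitution maps \eqref{SW} to itself.

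\subsection{Lagrangian formulation}

Fix a smooth bounded connected domain $\Om\subset\mathbb R^2$. Fix also $w\in C^\infty(\bar\Om)$ with $w>0$ in $\Om$ and $w=0$, $\nabla w\ne0$ on $\pa\Om$. A \emph{state} is a triple $U=(X,\kappa,\psi)$ of functions of $y\in\bar\Om$, where $X$ is an orientation preserving embedding into $\mathbb R^2$ and $\kappa>0$. It describes the surface
\[
\bX=(X,H),\qquad H=w\kappa,
\]
and the value $\psi$ of the potential on it. We write $\nabla=\nabla_y$, $J=\det DX$ and $\nabla_x=(DX)^{-\top}\nabla$.

We parametrize the fluid by $(x,z)=(X(y),\sigma H(y))$ with $(y,\sigma)\in Q=\Om\times(0,1)$. The notations $u|_0$, $u|_1$ and $\bar u$ stand for the values at $\sigma=0,1$ and the mean in $\sigma$. The horizontal gradient of $H^ju$ at fixed $z$ is $H^{j-1}\cD_ju$, where
\[
\cD_j=H\nabla_x+(\nabla_xH)(j-\sigma\pa_\sigma).
\]
Hence the potential is $\psi+\mu H^2\chi$, with
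\begin{equation}\label{Dir}
\mathcal P\chi:=\chi_{\sigma\sigma}+\mu\,\cD_1\cdot\cD_2\chi=-\Delta_x\psi,\qquad\chi|_1=0,\qquad\chi_\sigma|_0=0 .
\end{equation}
The velocity at the surface is $\mathbf u=(\mathbf v,W)$, where
\[
W=H\chi_\sigma|_1,\qquad\mathbf v=\nabla_x\psi-\mu W\nabla_xH .
\]
If $y$ labels the surface particles, then \eqref{WWr} is equivalent to
\begin{equation}\label{main}
F(U):=\Big(X_\tau-\mathbf v,\ \ \kappa_\tau-\kappa\chi_\sigma|_1,\ \ \psi_\tau-\tfrac12|\mathbf v|^2-\tfrac\mu2W^2+\Pi(H)\Big)=0 .
\end{equation}
For $\eps=0$ we have $\chi=\frac12(1-\sigma^2)\Delta_x\psi$, and \eqref{main} is the Lagrangian form of \eqref{SW}.

We also need
\[
\mathbf n=\pa_1\bX\times\pa_2\bX=J(-\nabla_xH,1),\qquad\mathbf p=(\mathbf v,\mu W),\qquad a=J^{-1}\big(\Pi'(H)+\pa_\tau(\mu W)\big).
\]
Here $a$ is the Taylor coefficient. The Dirichlet--Neumann operator is $\cN\theta=\mathbf n\cdot\mathbf u$, where $\mathbf u$ is computed with $\theta$ in place of $\psi$. At $\mu=0$ it reduces to
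\[
\cN_0\theta=-\dv(w\mathcal A\nabla\theta),\qquad\mathcal A=\kappa J(DX^\top DX)^{-1}.
\]

\subsection{Notation}

Let $I=[0,\tau_1]$ with $0<\tau_1\le1$. To a parameter $\Lambda\ge2$ we attach a time scale and a length scale,
\[
\delta=\Lambda^{-1}(s+\Lambda^{-4})^{3/2},\qquad\ell=\Lambda^{-14}\le\delta^2 .
\]
For functions on $I\times\bar\Om$ we set
\[
[f]_K=[f]_K^\Lambda=\max_{m+|\alpha|\le K}\ \sup\ \delta^m\ell^{|\alpha|}|\pa_\tau^m\pa_y^\alpha f| .
\]
This is an algebra norm, and it decreases as $\Lambda$ increases. For $\Lambda=2$ it is equivalent to the $C^K$ norm. One derivative costs at most a factor $\Lambda^{14}$. We call $f$ \emph{flat} if it vanishes at $\tau=0$ to the order of the norm in which it is measured. Flat functions are extended by zero to $\tau<0$.

At a fixed time, for functions on $\Om$ or $Q$, we put $\bZ u=(u,\,u_\sigma,\,\sqrt\mu\,w\nabla u)$ and
\[
\|u\|_k=\sum_{|\alpha|\le k}\ell^{|\alpha|}\|\pa_y^\alpha u\|_{L^2},\qquad
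\|u\|^{(i)}_{M,k}=\sum_{m\le M}\delta^m\|\bZ^i\pa_\tau^mu\|_k\quad(i=0,1,2).
\]
The superscript is omitted when $i=0$. An estimate that holds with $\ell=1$ at all orders up to $k$ holds in $\|\cdot\|_k$ uniformly in $\ell$. We have $\|u|_1\|_k\lesssim\|u\|_k+\|u_\sigma\|_k$. For functions on $I\times\Om$, the Sobolev inequality gives
\begin{equation}\label{Sob}
[f]_K\lesssim\ell^{-1}\sup_\tau\|f\|_{K,K+2}.
\end{equation}
If $s<\delta$, then $s\lesssim\Lambda^{-4}$ and $\delta\lesssim\Lambda^{-7}$. Therefore
\begin{equation}\label{mu}
\delta^j|\pa_\tau^j\mu|\lesssim\eps^2(s+\delta)^6\lesssim
\begin{cases}\mu&\text{if }s\ge\delta,\\ \ell^2&\text{if }s<\delta.\end{cases}
\end{equation}

\subsection{Main theorem in Lagrangian coordinates}

\begin{definition}\label{D:reg}
A smooth global solution of \eqref{PV}--\eqref{SW} is \emph{regular at infinity} if its rescaled Lagrangian variables extend to a curve of states $U_*\in C^\infty([0,1]\times\bar\Om)$.
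\end{definition}

\begin{theorem}\label{T2}
Let $U_*\in C^\infty(I\times\bar\Om)$ be a curve of states that solves \eqref{main} with $\eps=0$. There is an absolute constant $k_0$ such that for each $k\ge k_0$ there exist $N_0$, $c_0>0$ and $C$ with the following property. If $\eps>0$ and
\[
e_0:=\eps^2+\|U^{\rm in}-U_*(0)\|_{C^{N_0}}\le c_0,
\]
then \eqref{main} has a unique solution $U\in C^k(I\times\bar\Om)$ with $U(0)=U^{\rm in}$, and
\begin{equation}\label{close}
\|U-U_*\|_{C^k(I\times\bar\Om)}\le Ce_0 .
\end{equation}
\end{theorem}

\begin{remark}
Theorem~\ref{T1} follows by taking $\tau_1=T/(1+T)$ or $\tau_1=1$. At $t=0$ the substitution \eqref{resc} changes $\psi$ by $-\frac12|X|^2+\eps^2H^2$, so equal physical data give $e_0=O(\eps^2)$. In the original variables the surface particle $y$ is at
\[
x=(1+t)X(\tau,y),\qquad\eps z=\eps(1+t)^{-2}w(y)\kappa(\tau,y).
\]
This gives the stated rates. When $\tau_1=1$ it also shows that the particles scatter:
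\[
x=(1+t)X(1,y)-X_\tau(1,y)+O\big((1+t)^{-1}\big).
\]
\end{remark}

\subsubsection*{A priori assumptions}

In Sections~\ref{S:ell} and~\ref{S:en}, $U$ is a curve of states that need not solve \eqref{main}. A star marks quantities computed from $U_*$. We use the assumptions
\begin{align}
[\pa^\beta(U-U_*)]_N&\le\eta\qquad(|\beta|\le3),\label{A1}\\
[\pa^\beta(a-1/J_*)]_N&\le\eta\qquad(|\beta|\le3),\label{A2}
\end{align}
where $\pa^\beta$ runs over derivatives in $(\tau,y)$.

In each estimate the orders $K,M,k$ are arbitrary. The integer $K'$ depends only on these orders and may increase from line to line. The assumptions are imposed with $N=K'$, and $\eps$ and $\eta$ are small in terms of $K'$ and $U_*$. Implicit constants may depend on $K'$ and $U_*$, but never on $\Lambda$, $\eps$ or $\tau$. Finally, $r$ denotes an \emph{absolute} constant, which may also increase from line to line. Thus we may lose many derivatives, but only a fixed power of $\Lambda$.

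\section{Elliptic estimates}\label{S:ell}

We start with two model problems whose coefficients are smooth and independent of $\Lambda$.

\begin{lemma}\label{L:model}
Let $\mathcal S=-\dv(w^2\mathcal G\nabla\,\cdot\,)$, where $\mathcal G$ is a smooth symmetric positive definite matrix on $\bar\Om$. Let $\mu>0$ be small in terms of $k$ and $\mathcal G$. Consider
\[
u_{\sigma\sigma}-\mu\mathcal Su=f,\qquad u_\sigma|_0=0,
\]
with one of the following conditions:
\begin{enumerate}
\item[(D)] $u|_1=0$, in which case we put $G=0$;
\item[(N)] $u_\sigma|_1=G|_1$ and $\bar u=0$, where the data satisfy $\bar f=G|_1$.
\end{enumerate}
There is a unique solution, and $\|\bZ^2u\|_k\lesssim\|f\|_k+\|\bZ G\|_k$.
\end{lemma}

\begin{proof}
We may take $\ell=1$. Suppose first that $u$ is smooth. Multiply the equation by $u$ and use the Poincar\'e inequality in $\sigma$. No term appears on $\pa\Om$, because $w$ vanishes there. We obtain
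\begin{equation}\label{first}
\|\bZ u\|_0\lesssim\|f\|_0+\|\bZ G\|_0,
\end{equation}
which also gives uniqueness.

Let $Z=\sqrt\mu\,w\pa_i$. Then $Zu$ solves the same problem with data $Zf+[Z,\mu\mathcal S]u$ and $ZG$. The commutator is bounded by $C\sqrt\mu\|\bZ^2u\|_0$. Multiply by $Zu$ and use the identities
\[
\int_QZf\,Zu=\int_Qf\,Z^*Zu,\qquad
\int_\Om(ZG\,Zu)|_1=\int_Q\big(ZG\,Zu+\sigma G_\sigma Z^*Zu+\sigma ZG\,Zu_\sigma\big).
\]
Both integrals are bounded by $C(\|f\|_0+\|\bZ G\|_0)\|\bZ^2u\|_0$. Since $u_{\sigma\sigma}$ is given by the equation, the case $k=0$ follows.

For $|\alpha|\le k$, the function $\pa^\alpha u$ solves the same problem with the additional source $[\pa^\alpha,\mu\mathcal S]u$. Since $\nabla(w^2\mathcal G)=O(w)$,
\[
\|[\pa^\alpha,\mu\mathcal S]u\|_0\lesssim\sqrt\mu\sum_{|\beta|\le k}\|\bZ\pa^\beta u\|_0 .
\]
This term is absorbed when $\mu$ is small.

For existence with smooth data, extend $w$, $\mathcal G$ and the data smoothly in $y$ to a torus. Replace $\mathcal S$ by $\mathcal S-\nu\Delta$ with $\nu>0$. The Lax--Milgram theorem, in the space $u|_1=0$ or $\bar u=0$, gives a smooth solution. Estimate \eqref{first} and its versions for $\pa^\alpha u$, $|\alpha|\le k+4$, are uniform in $\nu$. Let $\nu\to0$ and restrict to $Q$. In case (N) the equation holds up to a function of $y$, which vanishes on $\Om$ because $\bar f=G|_1$. General data are approximated by smooth data, by shifting toward the interior and mollifying.
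\end{proof}

The second model is covered by a theorem of Baouendi and Goulaouic \cite{BG}. Let $\mathcal A_*$ be smooth, symmetric and positive definite on $\bar\Om$, and let $J_*$ be smooth and positive. Then, for every $k\ge0$, the operator $L_*=-\dv(w\mathcal A_*\nabla\,\cdot\,)+J_*$ is an isomorphism from $\{u\in H^{k+1}:wu\in H^{k+2}\}$ onto $H^k(\Om)$. Thus
\begin{equation}\label{BG}
\|u\|_k+\|\nabla u\|_k+\|w\nabla^2u\|_k\lesssim\|L_*u\|_k .
\end{equation}
It follows that the variational solution of $L_*u=g+\dv(w\mathbf F)$ satisfies
\begin{equation}\label{BG2}
\|u\|_k+\|\nabla u\|_k\lesssim\|g\|_k+\|\mathbf F\|_k .
\end{equation}
Indeed, let $u_1\in H^{k+1}\cap H^1_0$ solve $\dv(\mathcal A_*\nabla u_1+\mathbf F)=0$. Then
\[
L_*(u-u_1)=g+\nabla w\cdot(\mathcal A_*\nabla u_1+\mathbf F)-J_*u_1,
\]
and \eqref{BG} applies. All constants are uniform for $\tau\in I$, by compactness.

For the Neumann problem we write the potential as $\Theta=\vartheta+\mu H\rho$, where $\vartheta=\vartheta(y)$, $\bar\rho=0$ and $\rho_\sigma|_0=0$. We define
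\[
\mathcal L(\vartheta,\rho)=\Big(\rho_{\sigma\sigma}+\mu\cD_0\cdot\cD_1\rho+H\Delta_x\vartheta,\ \
\big(\rho_\sigma-\nabla_xH\cdot(\nabla_x\vartheta+\mu\cD_1\rho)+\vartheta\big)\big|_1\Big).
\]
If $\mathcal L(\vartheta,\rho)=(0,G|_1)$, then $\Theta$ is the harmonic extension of $\theta=\Theta|_1$, and
\begin{equation}\label{flux}
\cN\theta=J(G|_1-\vartheta)=\cN_0\vartheta+\mu\dv\big(w\mathcal A\,\rho|_1\nabla H\big).
\end{equation}
The second equality is the Laplace equation integrated in $z$. It uses the fact that the mean of $\cD_1\rho$ is $-\rho|_1\nabla_xH$.

\begin{proposition}\label{P:ell}
Assume \eqref{A1}. Put $k^+=k$ at times when $s\ge\delta$, and $k^+=k+2M$ otherwise. The following problems are uniquely solvable, with the stated bounds.
\begin{enumerate}
\item[(a)] If $\mathcal P\chi=f$ with the boundary conditions in \eqref{Dir}, then $\|\chi\|^{(2)}_{M,k}\lesssim\|f\|_{M,k^+}$.
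\item[(b)] If $\mathcal L(\vartheta,\rho)=(0,G|_1)$, then
$\|\vartheta\|_{M,k}+\|\nabla\vartheta\|^{(1)}_{M,k}+\|\rho\|^{(2)}_{M,k}\lesssim\|G\|^{(1)}_{M,k^+}$.
\item[(c)] If $(\cN_0+J)u=g+\dv(w\mathbf F)$, then
$\|u\|_{M,k}+\|\nabla u\|_{M,k}\lesssim\|g\|_{M,k}+\|\mathbf F\|_{M,k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=0$ and $s>0$. Take $\mathcal G=\kappa_*^2(DX_*^\top DX_*)^{-1}$ in Lemma~\ref{L:model}. By \eqref{A1}, the difference between $\mathcal P\chi$ and $\chi_{\sigma\sigma}-\mu\mathcal S\chi$ is at most $C(\eta+\sqrt\mu)\|\bZ^2\chi\|_k$ in the norm $\|\cdot\|_k$. A Neumann series gives (a). In the same way (c) follows from \eqref{BG2}.

For (b) we measure $(\vartheta,\rho)$ and the data $(f,G|_1)$ by
\[
\|\vartheta\|_k+\|\nabla\vartheta\|_k+\|w\nabla^2\vartheta\|_k+\|\bZ^2\rho\|_k
\qquad\text{and}\qquad\|f\|_k+\inf\|\bZ G\|_k,
\]
where the infimum is over extensions of $G|_1$. In these norms $\mathcal L$ is within $C(\eta+\sqrt\mu)$ of the operator
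\[
(\vartheta,\rho)\mapsto\big(\rho_{\sigma\sigma}-\mu\mathcal S\rho+H_*\Delta_*\vartheta,\ \ \rho_\sigma|_1-\nabla_*H_*\cdot\nabla_*\vartheta+\vartheta\big),
\]
where $\nabla_*$ and $\Delta_*$ are $\nabla_x$ and $\Delta_x$ for $X_*$. This operator is invertible. Averaging its first component and subtracting from the second gives $L_*\vartheta=J_*(G|_1-\bar f)$, to which \eqref{BG} applies. Case (N) of Lemma~\ref{L:model} then determines $\rho$. Hence $\mathcal L$ is invertible too.

Now let $M>0$. By \eqref{A1} and \eqref{mu}, the operators $\delta^j\pa_\tau^j\mathcal P$ and $\delta^j\pa_\tau^j\mathcal L$ are bounded between the same spaces when $s\ge\delta$. When $s<\delta$ they are bounded from order $k+2$ to order $k$, since the factor $\ell^2$ in \eqref{mu} pays for two derivatives in $y$. For (c), a time derivative of the operator produces the admissible terms $\dv(w\,\pa_\tau^j\mathcal A\,\nabla u)$ and $(\pa_\tau^jJ)u$. The Leibniz rule and induction on $M$ give the three bounds. They are uniform in $s>0$, so the solutions extend to $s=0$.
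\end{proof}

\begin{proposition}\label{P:F}
Assume \eqref{A1}, and let $\Phi$ be any of the maps $\mathbf v,W,a,F$. Then
\begin{equation}\label{tame}
[D^j\Phi(U)(V,\dots,V)]_K\lesssim\Lambda^r[V]_{K'}^j\qquad(j=0,1,2).
\end{equation}
Moreover $\|F(U_*)\|_{C^K}+\|a(U_*)-1/J_*\|_{C^K}\lesssim\eps^2$.
\end{proposition}

\begin{proof}
These maps are differential expressions in $U$ and $\chi_\sigma|_1$. The variations of $\chi$ solve $\mathcal P\dot\chi=-\dot{\mathcal P}\chi-(\Delta_x\psi)^{\displaystyle\cdot}$ and the analogous equation of second order. So \eqref{tame} follows from at most three applications of Proposition~\ref{P:ell}(a) and from \eqref{Sob}.

For the last assertion take $\Lambda=2$ and $U=U_*$. With $\chi_0=\frac12(1-\sigma^2)\Delta_x\psi$ we have $\mathcal P(\chi-\chi_0)=-\mu\cD_1\cdot\cD_2\chi_0$. The right-hand side is $O(\eps^2)$ with all its derivatives.
\end{proof}

\section{Energy estimates}\label{S:en}

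Throughout this section we assume \eqref{A1} and \eqref{A2}. We put $\fm=1/a$, which is positive.

\subsection{The linearized equations}

For a variation $V=(\dot X,\dot\kappa,\dot\psi)$ put $\dot\bX=(\dot X,w\dot\kappa)$ and $Y=(DX)^{-1}\dot X$. The good unknowns are
\[
\cT V=(\xi,\theta)=(\mathbf n\cdot\dot\bX,\ \dot\psi-\mathbf p\cdot\dot\bX).
\]
We write $\mathbf R=\bX_\tau-\mathbf u$ and let $R$ be the last component of $F(U)$.

\begin{lemma}\label{L:lin}
We have
\begin{equation}\label{lin}
\cT\,DF(U)V=\big(\xi_\tau-\cN\theta,\ \theta_\tau+a\xi\big)+\mathcal Q,
\end{equation}
where $\mathcal Q$ is bilinear in $F(U)$ and $V$:
\[
\mathcal Q=\Big(-\dot\bX\cdot(\pa_1\mathbf R\times\pa_2\bX+\pa_1\bX\times\pa_2\mathbf R),\ \ Y^i(\pa_iR-\mathbf p\cdot\pa_i\mathbf R)\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathsf M$ be the Eulerian velocity gradient at the surface. It is trace free, so $\mathsf Mb\times c+b\times\mathsf Mc=-\mathsf M^\top(b\times c)$ for all vectors $b,c$. Since $\pa_i\mathbf u=\mathsf M\pa_i\bX$,
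\[
\mathbf n_\tau=-\mathsf M^\top\mathbf n+\pa_1\mathbf R\times\pa_2\bX+\pa_1\bX\times\pa_2\mathbf R .
\]
The Eulerian variation of $\phi$ is harmonic, satisfies the condition on the floor and has surface value $\theta$. Hence
\[
\mathbf n\cdot\dot{\mathbf R}=\mathbf n\cdot\dot\bX_\tau-\mathbf n\cdot\mathsf M\dot\bX-\cN\theta .
\]
These two identities give the first component of \eqref{lin}.

Next, $\dot R=\dot\psi_\tau-\mathbf p\cdot\dot{\mathbf u}+\Pi'w\dot\kappa$. Therefore
\[
\dot R-\mathbf p\cdot\dot{\mathbf R}=\theta_\tau+(\mathbf p_\tau+\Pi'e_3)\cdot\dot\bX .
\]
Differentiating $\mathbf p\cdot\pa_i\bX=\pa_i\psi$ in $\tau$ gives $(\mathbf p_\tau+\Pi'e_3)\cdot\pa_i\bX=\pa_iR-\mathbf p\cdot\pa_i\mathbf R$. The second component follows from $\dot\bX=Y^i\pa_i\bX+J^{-1}\xi e_3$.
\end{proof}

Since $w+|\nabla_xH|^2$ is bounded below, $\cT$ has a right inverse $\cT^\dagger$. It is given by
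\[
\dot\kappa=\frac{\xi}{J(w+|\nabla_xH|^2)},\qquad\dot X=-\dot\kappa\nabla_xH,\qquad\dot\psi=\theta+\mathbf p\cdot\dot\bX .
\]
The kernel of $\cT$ consists of the infinitesimal relabelings
\[
\mathcal R_YU=(Y\cdot\nabla X,\ Y\cdot\nabla\kappa+c\kappa,\ Y\cdot\nabla\psi),\qquad Y\cdot\nabla w=cw .
\]
Indeed, $\cT V=0$ means $\dot\bX=Y\cdot\nabla\bX$ and $\dot\psi=Y\cdot\nabla\psi$, and then $c=(\dot\kappa-Y\cdot\nabla\kappa)/\kappa$. We regard $c$ as part of $Y$. The equations commute with time-independent diffeomorphisms of $\bar\Om$, so
\begin{equation}\label{relabel}
DF(U)\mathcal R_YU=\mathcal R_{Y_\tau}U+\mathcal R_YF(U).
\end{equation}
Eliminating $\xi$ from \eqref{lin} leads to the operator
\[
\Box\theta=\pa_\tau(\fm\theta_\tau)+\cN\theta .
\]

\subsection{Energy identities}

The kinetic energy of a potential $\Theta$ is the quadratic form $\fB=\fB^h+\fB^v$, where
\[
\fB^h(\Theta)=\int_QJH\big|\nabla_x\Theta-\sigma H^{-1}\Theta_\sigma\nabla_xH\big|^2,\qquad
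\fB^v(\Theta)=\frac1\mu\int_QJH^{-1}\Theta_\sigma^2 .
\]
It is comparable to $\int_Q(w|\nabla\Theta|^2+\mu^{-1}w^{-1}\Theta_\sigma^2)$. Let $\mathbb E$ be the completion, in the norm $(\fB(\Theta)+\|\Theta\|_0^2)^{1/2}$, of the smooth functions of the form $\vartheta(y)+w\rho(y,\sigma)$. This space does not depend on $\tau<1$.

For a trace $\theta$ at $\sigma=1$, let $\mathcal H\theta\in\mathbb E$ be the extension of least energy, and put $\fn(\theta,\theta')=\fB(\mathcal H\theta,\mathcal H\theta')$. Green's formula holds for the regular solutions of Section~\ref{S:ell}, because the boundary term on $\pa\Om$ contains the factor $H$. So $\mathcal H$ agrees with the harmonic extension used there, and $\fn(\theta,\theta')=\int_\Om\theta'\cN\theta$.

The next lemma is the source of the monotonicity that we need.

\begin{lemma}\label{L:equi}
If $\Theta=\mathcal H\theta$, then $\fB^v(\Theta)\le\fB^h(\Theta)+C\sqrt\mu\,\fB(\Theta)$.
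\end{lemma}

\begin{proof}
For $0\le b<1$ the function $\Theta_b(y,\sigma)=\Theta(y,b+(1-b)\sigma)$ lies in $\mathbb E$ and has the same trace as $\Theta$. Change variables in $\sigma$ and enlarge the interval $(b,1)$ to $(0,1)$. This gives
\[
\fB(\Theta)\le\fB(\Theta_b)\le\frac1{1-b}\int_QJH\big|\nabla_x\Theta-(\sigma-b)H^{-1}\Theta_\sigma\nabla_xH\big|^2+(1-b)\fB^v(\Theta).
\]
Equality holds at $b=0$, so the derivative of the right-hand side there is nonnegative. It equals $\fB^h-\fB^v$ plus a cross term bounded by $C(\fB^h)^{1/2}(\mu\fB^v)^{1/2}$.
\end{proof}

The high-order estimate will be used twice, so we state it abstractly. Primes and superscripts denote time derivatives. For bilinear forms, $|\mathfrak b|\le\lambda\fn$ means $|\mathfrak b(u,v)|\le\lambda\,\fn(u,u)^{1/2}\fn(v,v)^{1/2}$.

\begin{lemma}\label{L:abs}
Let $\fn$ be a time-dependent nonnegative symmetric form with a fixed domain in $L^2(\Om)$. Let $\fm$ be a function bounded above and below by positive constants, and let $0\le d\le C$ be a function of time. Suppose that there are a large constant $\Xi$ and a function $0\le\lambda\le C$ with $\int\lambda\le C$ such that, for $j\le M+1$,
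\begin{gather*}
|\fm^{(j)}|+|d^{(j)}|\le\lambda\Xi^{j-1}\ \ (j\ge1),\qquad|\fn^{(j)}|\le\lambda\Xi^{j-1}\fn\ \ (j\ge2),\\
|\fn'|\le C\fn,\qquad\fn'(u,u)\le\lambda\fn(u,u).
\end{gather*}
If $f$ is flat at the initial time, then the equation $(\fm\theta')'+d\fm\theta'+\fn(\theta,\cdot)=f$ has a flat variational solution, and
\[
\sum_{m\le M}\Xi^{-m}\Big(\|\theta^{(m+1)}\|_0+\fn(\theta^{(m)},\theta^{(m)})^{1/2}\Big)\lesssim\int\sum_{m\le M}\Xi^{-m}\|f^{(m)}\|_0 .
\]
\end{lemma}

\begin{proof}
It suffices to prove the bound for Galerkin approximations with zero data, which are flat. Write $\theta_m=\theta^{(m)}$ and
\[
E=\frac12\sum_{m\le M}\Xi^{-2m}\Big(\int\fm\theta_{m+1}^2+\fn(\theta_m,\theta_m)\Big).
\]
Differentiate the equation $m$ times and test it with $\Xi^{-2m}\theta_{m+1}$. The term $d\int\fm\theta_{m+1}^2$ has a good sign. The terms with derivatives on $\fm$ or $d$ are $O(\lambda E)$. For $1\le j\le m$ we use
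\[
\fn^{(j)}(\theta_{m-j},\theta_{m+1})=\big(\fn^{(j)}(\theta_{m-j},\theta_m)\big)'-\fn^{(j+1)}(\theta_{m-j},\theta_m)-\fn^{(j)}(\theta_{m-j+1},\theta_m).
\]
We add the total derivatives to $E$. The resulting energy is $\tilde E=(1+O(\Xi^{-1}))E$.

The first derivative of $\fn$ now contributes $(m+\frac12)\Xi^{-2m}\fn'(\theta_m,\theta_m)$ to $\tilde E'$, and this is at most $C\lambda E$. The terms containing higher derivatives of $\fn$ are $O(\lambda E)$. Hence
\[
\tilde E'\lesssim\lambda\tilde E+\tilde E^{1/2}\sum_{m\le M}\Xi^{-m}\|f^{(m)}\|_0,
\]
and Gronwall's inequality concludes the proof.
\end{proof}

\subsection{Solution of the linear wave equation}

\begin{proposition}\label{P:wave}
Let $\Lambda$ be large in terms of $K$. For every flat $f$ there is a flat $\theta$ with
\[
[\theta]_K\lesssim\Lambda^r[f]_{K'},\qquad[\Box\theta-f]_0\lesssim\Lambda^{r-K}[f]_{K'} .
\]
\end{proposition}

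\begin{proof}
{\bf Step 1. Time derivatives for $s\ge\Lambda^{-4}$.} In this region $\delta\simeq\Lambda^{-1}s^{3/2}$ and $\delta\le s$. We use a new time variable, whose derivative is ${}'=s^{3/2}\pa_\tau$. Then $s'=-s^{3/2}$, and $\Box\theta=f$ becomes
\[
(\fm\theta')'+\tfrac32s^{1/2}\fm\theta'+s^3\cN\theta=s^3f .
\]
We apply Lemma~\ref{L:abs} to the form $\tilde\fn=s^3\fn$, with $\Xi=\Lambda$, $d=\frac32s^{1/2}$ and $\lambda=Cs$. The integral of $\lambda$ in the new time is $C\int s^{-1/2}d\tau\le2C$.

By \eqref{A1} and \eqref{A2}, the $j$-th derivatives of $\fm$, $DX$, $\kappa$ and $\nabla H$ are $O(s^{3/2}\Lambda^{j-1})$ for $j\ge1$. Also $(s^p)^{(j)}=O(s^{p+j/2})$. This verifies the hypotheses on $\fm$ and $d$. For $\tilde\fB=s^3\fB$ it gives
\begin{equation}\label{Bder}
\tilde\fB'=3s^{1/2}\,s^3(\fB^v-\fB^h)+O(s^{3/2})\tilde\fB,\qquad
|\tilde\fB^{(j)}|\lesssim(s^{j/2}+s^{3/2}\Lambda^{j-1})\tilde\fB .
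\end{equation}
The last coefficient is $O(s^{1/2})$ for $j=1$ and $O(s\Lambda^{j-1})$ for $j\ge2$.

We have $\tilde\fB(\mathcal H\theta,\varphi)=0$ whenever $\varphi|_1=0$, and $\mathcal H^{(j)}\theta$ has zero trace for $j\ge1$. Differentiating this relation gives, by induction,
\begin{equation}\label{Hder}
\tilde\fB(\mathcal H^{(j)}\theta)^{1/2}\lesssim s^{1/2}\Lambda^{j-1}\tilde\fB(\mathcal H\theta)^{1/2}\qquad(j\ge1).
\end{equation}
It also gives $\tilde\fn'(\theta,\theta)=\tilde\fB'(\mathcal H\theta)$. Differentiating the last identity and using \eqref{Bder} and \eqref{Hder}, we find $|\tilde\fn'|\lesssim\tilde\fn$ and $|\tilde\fn^{(j)}|\lesssim s\Lambda^{j-1}\tilde\fn$ for $j\ge2$. Finally, Lemma~\ref{L:equi} and \eqref{Bder} yield the one-sided bound
\[
\tilde\fn'(\theta,\theta)\le C(s^{1/2}\sqrt\mu+s^{3/2})\,\tilde\fn(\theta,\theta)\le Cs\,\tilde\fn(\theta,\theta).
\]

Lemma~\ref{L:abs} now provides a solution $\theta$. Let $\Theta=\mathcal H\theta$. The new time interval has length $O(\Lambda^2)$, and $\fB\le\Lambda^{12}\tilde\fB$. Moreover $\delta^m\pa_\tau^m$ is a combination, with bounded coefficients, of the operators $\Lambda^{-j}(s^{3/2}\pa_\tau)^j$ with $j\le m$. Together with \eqref{Hder}, this gives
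\begin{equation}\label{base}
\|\Theta\|^{(1)}_{M,0}\lesssim\Lambda^r[f]_M\qquad\text{for every }M .
\end{equation}

{\bf Step 2. Spatial derivatives for $s\ge\Lambda^{-4}$.} Put
\[
G=J^{-1}\big(f-\pa_\tau(\fm\Theta_\tau)\big)+\bar\Theta .
\]
We claim that $\Theta$ is the potential given by Proposition~\ref{P:ell}(b) with data $G$. The difference $\Psi$ of the two satisfies $\fB(\Psi)+\int J\bar\Psi\,\Psi|_1=0$, and $\|\Psi|_1-\bar\Psi\|_0^2\lesssim\mu\fB(\Psi)$. So $\Psi=0$ for small $\mu$.

Since $\nabla\Theta=\nabla\vartheta+\mu\nabla(H\rho)$ and $s\ge\delta$, Proposition~\ref{P:ell}(b) gives
\[
\|\nabla\Theta\|^{(1)}_{M,k}\lesssim\|G\|^{(1)}_{M,k}\lesssim\delta^{-2}\|\Theta\|^{(1)}_{M+2,k}+\|f\|^{(1)}_{M,k}.
\]
As $\ell\le\delta^2$, it follows that
\[
\|\Theta\|^{(1)}_{M,k+1}\lesssim\|\Theta\|^{(1)}_{M+2,k}+[f]_{M+k+1}.
\]
No power of $\Lambda$ is lost here. Induction on $k$, starting from \eqref{base}, and then \eqref{Sob} give $[\theta]_K\lesssim\Lambda^r[f]_{K'}$ on this region. If $\tau_1\le1-\Lambda^{-4}$, the proof is complete.

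Otherwise, multiply $\theta$ by a smooth function of $\Lambda^4s$ that equals $1$ for $s\ge2\Lambda^{-4}$ and $0$ for $s\le\Lambda^{-4}$. Subtract $\Box$ of the product from $f$. At the cost of a factor $\Lambda^r$, this reduces the problem to a source supported in $s\le2\Lambda^{-4}$.

{\bf Step 3. A parametrix for $s\le2\Lambda^{-4}$.} Here $\delta\simeq\Lambda^{-7}$ and $\sqrt\mu\lesssim\Lambda^{-12}$. By \eqref{mu}, $\delta^j|\pa_\tau^j\mu|\lesssim\Lambda^{-24}$. Write $\langle f\rangle_K=\sup_\tau\|f\|_{K,K}$. We show that for $f$ supported in this region there is $\theta$, supported in the same region, with
\begin{equation}\label{param}
\langle\theta\rangle_K\lesssim\langle f\rangle_{K'},\qquad\langle\Box\theta-f\rangle_K\lesssim\Lambda^{-2}\langle f\rangle_{K'} .
\end{equation}
Normalize $\langle f\rangle_{K'}=1$. First solve the shallow water equation
\[
\pa_\tau(\fm\pa_\tau u)+\cN_0u=f .
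\]
Lemma~\ref{L:abs} applies in the time $\tau$, with $d=0$, $\lambda=C$ and $\Xi=\Lambda^7$. The interval has length at most $2\Lambda^{-4}$, so $\|u\|_{M,0}\lesssim\Lambda^{-8}$. Proposition~\ref{P:ell}(c) gives $\|u\|_{M,k+1}\lesssim\|u\|_{M+2,k}+\ell$. Hence $\langle u\rangle_K\lesssim\Lambda^{-8}$.

Next put
\[
G=J^{-1}\cN_0u+u=J^{-1}\big(f-\pa_\tau(\fm\pa_\tau u)\big)+u .
\]
Then $\langle G\rangle_K\lesssim\Lambda^6$. Since $\sqrt\mu/\ell\lesssim\Lambda^2$, we have $\|G\|^{(1)}_{K,K}\lesssim\Lambda^8$. Let $(\vartheta,\rho)$ solve $\mathcal L(\vartheta,\rho)=(0,G)$, and define $\theta=\vartheta+\mu H\rho|_1$. Proposition~\ref{P:ell}(b) gives $\langle\rho|_1\rangle_K\lesssim\Lambda^8$. By \eqref{flux},
\[
\cN\theta=\cN_0u+J(u-\vartheta),\qquad(\cN_0+J)(u-\vartheta)=\mu\dv\big(w\mathcal A\,\rho|_1\nabla H\big).
\]
Proposition~\ref{P:ell}(c) now shows that $u-\vartheta$ and $u-\theta$ are $O(\Lambda^{-16})$ in $\langle\cdot\rangle_K$. Therefore
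\[
\Box\theta-f=\pa_\tau\big(\fm\pa_\tau(\theta-u)\big)+J(u-\vartheta)
\]
is $O(\Lambda^{14-16})$. This proves \eqref{param}.

We apply \eqref{param} to the error, repeat $K$ times and add the results. The final error is $O(\Lambda^{-2K})$. One use of \eqref{Sob} completes the proof.
\end{proof}

\begin{proposition}[Approximate inverse]\label{P:inv}
Let $\Lambda$ be large in terms of $K$. For every flat $f$ there is a flat $V$ with
\[
[V]_K\lesssim\Lambda^r[f]_{K'},\qquad
[DF(U)V-f]_0\lesssim\Lambda^r\big([F(U)]_{K'}+\Lambda^{-K}\big)[f]_{K'} .
\]
\end{proposition}

\begin{proof}
Let $(g_1,g_2)=\cT f$. Use Proposition~\ref{P:wave}, at a sufficiently high order, to solve
\[
\Box\theta=\pa_\tau(\fm g_2)-g_1+g
\]
with a small error $g$. Put $\xi=\fm(g_2-\theta_\tau)$, $V_1=\cT^\dagger(\xi,\theta)$ and $E=DF(U)V_1-f$. By Lemma~\ref{L:lin}, $\cT E=(-g,0)+\mathcal Q$.

The triple $E-\cT^\dagger\cT E$ lies in the kernel of $\cT$, so it equals $\mathcal R_{Y_1}U$ for some $Y_1$. Let $Y=\int_0^\tau Y_1$ and $V=V_1-\mathcal R_YU$. The condition $Y\cdot\nabla w=cw$ is preserved by the integration. By \eqref{relabel},
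\[
DF(U)V-f=\cT^\dagger\big((-g,0)+\mathcal Q\big)-\mathcal R_YF(U).
\]
Both bounds follow from Propositions~\ref{P:F} and~\ref{P:wave}.
\end{proof}

\section{Nonlinear iteration and proof of the main theorem}\label{S:it}

{\bf Choice of orders.} Fix $r\ge42$ for which Propositions~\ref{P:F} and~\ref{P:inv} hold. Let $k_1$ be the order $K'$ in \eqref{tame} for $K=0$. Put
\[
B=20r+28k,\qquad K=8B+2k_1 .
\]
Let $K_1\ge1$ be the order $K'$ in Proposition~\ref{P:inv} for this $K$, and let $K_2=10K_1$. Let $N$ be so large that order $N-3$ suffices in \eqref{A1} and \eqref{tame} for output order $K_2$. None of these choices involves $\Lambda$.

{\bf The first approximation.} We take
\[
U_0=U_*+\sum_{m=0}^{K_2+1}\frac{\tau^m}{m!}b_m,\qquad b_0=U^{\rm in}-U_*(0).
\]
Here $-b_{m+1}$ is the $m$-th time derivative at $\tau=0$ of $F$, evaluated on the sum up to $b_m$. Since $F(U)-U_\tau$ depends only on $U$ at the same time, $F(U_0)$ is flat to order $K_2$. By Proposition~\ref{P:F} with $\Lambda=2$ and induction on $m$, we can choose $N_0$ so that
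\begin{equation}\label{start}
\|U_0-U_*\|_{C^N}+\|F(U_0)\|_{C^{K_2}}+\|a(U_0)-1/J_*\|_{C^{K_2}}\le C_1e_0 .
\end{equation}

{\bf The iteration.} Let $\Lambda_0$ be large, $\Lambda_{j+1}=\Lambda_j^{5/4}$ and $e=C_1\Lambda_0^Be_0$. We first fix $\Lambda_0$ and then take $c_0$ so small that $e$ is small. We construct $U_{j+1}=U_j+\tilde V_j$, with $\tilde V_j$ smooth and vanishing to infinite order at $\tau=0$, such that
\begin{equation}\label{ind}
[F(U_j)]_0\le e\Lambda_j^{-B},\qquad[\tilde V_j]_N^{\Lambda_{j+1}}\le e\Lambda_{j+1}^{-B/2}.
\end{equation}
The first bound holds for $j=0$ by \eqref{start}. Suppose that $U_j$ has been constructed.

We sum the increments, using \eqref{start}, \eqref{ind}, \eqref{tame} and the monotonicity of the norms in $\Lambda$. Since $B/2>r+42$, we find that $U_j$ satisfies \eqref{A1} and \eqref{A2} at the scale $\Lambda_j$, to the required orders and with $\eta\lesssim e$. We also find that $[F(U_j)]^{\Lambda_j}_{K_2}\lesssim e$. The interpolation inequality \eqref{interp} then gives
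\[
[F(U_j)]_{K_1}^{\Lambda_j}\lesssim e\Lambda_j^{-0.9B}.
\]
Moreover $F(U_j)$ is flat. Proposition~\ref{P:inv} with $f=-F(U_j)$ provides $V_j$ with
\[
[V_j]_K^{\Lambda_j}\lesssim e\Lambda_j^{-0.8B},\qquad[F(U_j)+DF(U_j)V_j]_0\lesssim e\Lambda_j^{r-1.8B}.
\]
Let $\tilde V_j=S_{\Lambda_{j+1}}V_j$, where $S_\Lambda$ is the operator of Lemma~\ref{L:smooth}. Then
\[
[\tilde V_j]_N^{\Lambda_{j+1}}\lesssim e\Lambda_j^{-0.8B},\qquad
[V_j-\tilde V_j]_{k_1}^{\Lambda_{j+1}}\lesssim\Lambda_j^{-K/8}\,e\Lambda_j^{-0.8B}.
\]
For large $\Lambda_0$ the first of these implies the second bound in \eqref{ind}. Taylor's formula and \eqref{tame} give
\[
[F(U_{j+1})]_0\lesssim e\Lambda_j^{r-1.8B}+\Lambda_{j+1}^r\big(e\Lambda_j^{-1.8B}+e^2\Lambda_j^{-1.6B}\big)\lesssim e\Lambda_j^{-1.5B}.
\]
For large $\Lambda_0$ this is at most $e\Lambda_{j+1}^{-B}$, which closes the induction.

We have $\|\tilde V_j\|_{C^k}\le e\Lambda_{j+1}^{14k-B/2}$, and these bounds are summable. So $U_j$ converges in $C^k(I\times\bar\Om)$ to a curve $U$ that satisfies \eqref{close} and $U(0)=U^{\rm in}$. The maps $X(\tau)$ are embeddings, since they are $C^1$ close to $X_*(\tau)$. If $k_0$ is large, \eqref{tame} with $\Lambda=2$ allows us to pass to the limit in $F(U_j)$. Hence $F(U)=0$.

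{\bf Uniqueness.} Let $\tilde U$ be another $C^k$ solution with the same data. Suppose that the two solutions agree up to a time $\tau_0<\tau_1$, and put $V=\tilde U-U$. If $\tau_0=0$, the equation determines the initial time derivatives, so $V$ is flat to a high order. We work up to a time slightly larger than $\tau_0$ and less than $1$. There $V$ is small and Proposition~\ref{P:F} applies with $\Lambda=2$.

Put $g=DF(U)V$. By Taylor's formula $\|g\|_{C^2}\lesssim\|V\|_{C^{k_2}}^2$ for an absolute order $k_2$. Interpolation with the high-order bound gives $\|g\|_{C^2}\lesssim\|V\|_{C^0}^{3/2}$ when $k_0$ is large.

Since $F(U)=0$, the term $\mathcal Q$ in \eqref{lin} vanishes. The energy identity for $\int a\xi^2+\fn(\theta,\theta)$ bounds $(\xi,\theta)=\cT V$ in $L^\infty_\tau L^2_y$ by $C\|g\|_{C^2}$. By interpolation, $\|(\xi,\theta)\|_{C^{k_2}}\lesssim\|g\|_{C^2}^{3/4}$. Now write $V=\cT^\dagger(\xi,\theta)+\mathcal R_YU$. By \eqref{relabel},
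\[
\mathcal R_{Y_\tau}U=g-DF(U)\cT^\dagger(\xi,\theta),\qquad Y(0)=0 .
\]
Integrating in time, we obtain
\[
\|V\|_{C^0}\lesssim\|g\|_{C^2}^{3/4}\lesssim\|V\|_{C^0}^{9/8}.
\]
As $V$ is small, it vanishes. So the solutions agree beyond $\tau_0$, and hence on $I$. This proves Theorem~\ref{T2}.\qed

\appendix

\section{Shallow water solutions that are regular at infinity}\label{A:reg}

\begin{lemma}
(i) Every solution \eqref{affine} is regular at infinity.

(ii) Let $(h_0,\psi_0)$ be any smooth data satisfying \eqref{PV}. For small $b>0$, the data $(b^2h_0,\ \frac12|x|^2+b\psi_0)$ generate a global solution of \eqref{SW} that is regular at infinity.
\end{lemma}

\begin{proof}
(i) The rescaled solution is again of the form \eqref{affine}, with the matrix $sA$ and the time $\tau$. The equation for the matrix conserves $\frac12|\dot A|^2+c/\det A$. So $\dot A$ is bounded and $\det A$ is bounded below. The rescaled matrix therefore exists for all $\tau$, and in particular on $[0,1]$.

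(ii) By the local theory \cite{CS,JM,IT}, smooth data satisfying \eqref{PV} generate a smooth solution $(h,\psi)$ of \eqref{PV}--\eqref{SW} on some interval $[0,T_0]$. For $b\le T_0$, the pair $(b^2h,b\psi)(b\tau,x)$ is a smooth solution on $[0,1]$. Inverting \eqref{resc} with $\eps=0$ gives the claim.
\end{proof}

\section{Interpolation and smoothing}

The scale $\delta$ is decreasing in $\tau$ and satisfies $|\pa_\tau^j\delta|\lesssim\delta(s+\Lambda^{-4})^{-j}\lesssim\delta^{1-j}$. In particular it is comparable to a constant on time intervals of length $c\delta$. The Landau--Kolmogorov inequality on boxes of size $c\delta\times\ell\times\ell$ therefore gives, uniformly in $\Lambda$,
\begin{equation}\label{interp}
[f]_j\lesssim[f]_0^{1-j/K}[f]_K^{j/K}\qquad(0\le j\le K).
\end{equation}

\begin{lemma}\label{L:smooth}
For each $K$ there are linear operators $S_\Lambda$ such that $S_\Lambda f$ is smooth and vanishes to infinite order at $\tau=0$, and $[S_\Lambda f]_N^\Lambda\le C_N[f]_0$ for every $N$. If $f$ is flat, $\Lambda'\ge\Lambda$ and $j\le K/2$, then
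\[
[f-S_{\Lambda'}f]_j^{\Lambda'}\lesssim(\Lambda/\Lambda')^{K/2}[f]_K^\Lambda .
\]
\end{lemma}

\begin{proof}
Extend $f$ by zero to $\tau<0$. Extend it in $y$ by an operator that is bounded on $C^j$ for all $j\le K$. Let $\varrho\in C_c^\infty((0,1)\times\mathbb R^2)$ have integral one and vanishing moments of orders $1,\dots,K$. Define
\[
S_\Lambda f(\tau,y)=\iint f(\tau-\delta(\tau)p,\ y-\ell q)\,\varrho(p,q)\,dp\,dq .
\]
Only earlier times enter, so $S_\Lambda f=0$ for $\tau\le0$. Moving all derivatives onto the kernel and using the bounds on $\pa_\tau^j\delta$ gives the first estimate.

The scales attached to $\Lambda'$ are at most $\Lambda/\Lambda'$ times those attached to $\Lambda$. Taylor's formula and the monotonicity of $\delta$ give
\[
[f-S_{\Lambda'}f]_0\lesssim(\Lambda/\Lambda')^K[f]_K^\Lambda .
\]
We also have $[f-S_{\Lambda'}f]_K^{\Lambda'}\lesssim[f]_K^\Lambda$. The second estimate follows from \eqref{interp}.
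\end{proof}

\end{document}
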